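\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Consequence}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cl}{\mathfrak A}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[The nonlinear square root problem]{Quadratic estimates and the Kato square root problem for nonlinear monotone operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kato square root estimate for nonlinear, strongly monotone systems $-\dv a(x,\nabla u)$ which are only measurable in $x$ and have no variational structure. The hypotheses are that $a$ is $C^{1,\alpha}$ in the gradient variable and that $u$ is Lipschitz. It follows that the associated parabolic problem has a square integrable time derivative. We also show that the estimate fails when either hypothesis is dropped, even for scalar operators arbitrarily close to the Laplacian.
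\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the quadratic estimate
\begin{equation}\label{kato}
\Q(u)^2:=\int_0^\infty\|u-(I+t^2\A)^{-1}u\|^2\,\frac{dt}{t^3}\ \approx\ \|\nabla u\|^2
\end{equation}
in $L_2(\R^n;\R^N)$, where $\A u=-\dv a(x,\nabla u)$ and the field $a(x,\xi)$ is measurable in $x$, and Lipschitz and strongly monotone in $\xi$.

When $\A$ is linear, $\Q(u)\approx\|\sqrt{\A}\,u\|$, and \eqref{kato} is the square root problem of Kato \cite{K}. In general, the functions with $\Q(u)<\infty$ form the interpolation class of D.~Br\'ezis \cite{DB} halfway between $L_2$ and the domain of $\A$. They are exactly the initial values for which the solution of
\begin{equation}\label{heat}
\partial_tU=\dv a(x,\nabla U),\qquad U(0)=u,
\end{equation}
has $\partial_tU\in L_2(\R_+\times\R^n)$.

Two cases of \eqref{kato} are known. If $a$ is the gradient in $\xi$ of a convex function, it follows from the energy identity for gradient flows \cite[Theorem 3.6]{HB}. If $a$ is linear, it is due to Coifman--McIntosh--Meyer \cite{CMM} for $n=1$, to Auscher--Hofmann--Lacey--McIntosh--Tchamitchian \cite{AHLMT} in general, and to \cite{AHMT} for systems. The linear theorem has since been carried to manifolds, boundary conditions, and fractional and kinetic operators; see for example \cite{AMR,BR,Ha,Ny}. Nonlinear interpolation \cite{Ta} handles Sobolev spaces of order less than one, but not the endpoint. The remaining case, in which $a$ is neither linear nor a gradient, is the nonlinear square root problem. We have not seen it stated as a conjecture, and we know of no earlier result on it for measurable coefficients.

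Our answer has two parts. Estimate \eqref{kato} holds for Lipschitz functions $u$ whenever $D_\xi a$ is H\"older continuous in $\xi$, with no smallness condition and with constants depending on $\|\nabla u\|_\infty$. It is false for fields that are merely Lipschitz in $\xi$. It is also false for general $u\in H^1$, even if $a$ is smooth in $\xi$.

The proof starts from the work of Axelsson, Keith and McIntosh \cite{AKM}. They reduce a quadratic estimate to a Carleson measure estimate for a principal part, prove this by a stopping time argument with test functions, and deduce that the square function depends in a Lipschitz way on the coefficients. Here the principal part is a nonlinear function of the average gradient, so it cannot be separated from its argument. We use Lipschitz dependence on the coefficients as the step in a Newton iteration. On a stopping time region we linearize about an exact solution which follows the gradient of $u$ to within $1/\Lambda$. The regions have total measure $O(\Lambda^2)$. On each of them the remainder is a problem of the same kind, with data smaller by $\Lambda^{-1}$ and a nonlinearity smaller by $\Lambda^{-\alpha}$. The last factor makes the iteration converge.

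Several other ideas are borrowed. The stopping time regions are coronas in the sense of David and Semmes \cite{DS}. The matrices $U_P$ in Section \ref{corsec} are a variant of the subadditive quantities of homogenization theory \cite{AKuM}, where linearization about solutions is also used \cite{AFK}. The threshold $C^{1,\alpha}$ is the one in Lyons' theory of integration along rough paths \cite{Ly}. The counterexample exploits the logarithmic effect found by Ajtai, Koml\'os and Tusn\'ady for optimal matchings \cite{AKT}.

\section{Statement of results}

Write $\R^m=\R^{N\times n}$ for the space of gradients and $\|\cdot\|$ for the norm of $L_2(\R^n)$. Cubes have sides parallel to the axes. A cube $B$ has side $\ell(B)$ and concentric dilates $\lambda B$, and $B(x,t)$ is the cube with centre $x$ and side $t$. We denote by $f_B$ the mean of $f$ on $B$, and put
\[
\|f\|_{q,B}=\big((|f|^q)_B\big)^{1/q},\qquad \|f\|_B=\|f\|_{2,B},\qquad [u]_B=\ell(B)^{-1}\inf_{c\in\R^N}\|u-c\|_B .
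\]
Consider the following hypotheses on $a:\R^n\times\R^m\to\R^m$, where $\kappa,\alpha\in(0,1]$.
\begin{itemize}
\item[(H1)] The field $a$ is measurable in $x$, and $a(x,0)=0$.
\item[(H2)] For all $x,\xi,\eta$,
\[
(a(x,\xi)-a(x,\eta))\cdot(\xi-\eta)\ge\kappa|\xi-\eta|^2,\qquad |a(x,\xi)-a(x,\eta)|\le\kappa^{-1}|\xi-\eta| .
\]
\item[(H3)] The derivative $Da=D_\xi a$ exists, and $|Da(x,\xi)-Da(x,\eta)|\le H|\xi-\eta|^\alpha$.
\end{itemize}
The class of fields satisfying (H1--3) is denoted $\cl(H)$. Constants depend only on $n,N,\kappa,\alpha$ unless we say otherwise. We often suppress the variable $x$.

Under (H1--2) the operator $\A$ is maximal monotone in $L_2$. Thus $J_t=(I+t^2\A)^{-1}$ is a contraction, and so is the solution map of \eqref{heat}; see \cite{HB}. A \emph{solution}, or $a$-solution, in a cube $B$ is a function $v\in H^1_{\rm loc}(B)$ with $\dv a(\nabla v)=0$. Put
\[
\beta(u,B)=\ell(B)^{-1}\inf\{\|u-v\|_B:\ v\text{ is a solution in }B\}.
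\]
Differences of solutions satisfy Caccioppoli's inequality. With Rellich's theorem, this shows that the infimum is attained. The first two results describe $\Q$.

\begin{prop}\label{parab}
Assume (H1--2). Let $u\in L_2$ and let $U$ solve \eqref{heat}. Then $\Q(u)^2\approx\int_0^\infty\|\partial_tU\|^2\,dt$, each side being finite when the other is.
\end{prop}

\begin{prop}\label{beta}
Assume (H1--2). For all $u\in H^1(\R^n;\R^N)$,
\[
\Q(u)^2\approx\int_0^\infty\!\!\int_{\R^n}\beta(u,B(x,t))^2\,\frac{dx\,dt}{t}.
\]
\end{prop}

These are the main results.

\begin{thm}\label{main}
Assume (H1--3). Let $u\in H^1(\R^n;\R^N)$ be Lipschitz and put $M=H^{1/\alpha}\|\nabla u\|_\infty$. Then
\[
(1+M)^{-1}\|\nabla u\|\lesssim\Q(u)\lesssim e^{CM}\|\nabla u\| .
\]
\end{thm}

\begin{thm}\label{counter}
Let $n\ge5$, $N=1$ and $\eps>0$. There are a field $a(x,\xi)=\xi+b(x,\xi)$ satisfying (H1--2), with $b$ $\eps$-Lipschitz in $\xi$, and a compactly supported $u\in H^1(\R^n)$, such that $\Q(u)=\infty$. One can arrange either of the following.
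\begin{enumerate}
\item[\rm(i)] The function $u$ is Lipschitz.
\item[\rm(ii)] For each $k\ge1$, the derivative $D_\xi^ka$ exists and is bounded.
\end{enumerate}
\end{thm}

We do not decide whether scalar counterexamples exist for $n=2,3,4$, or whether the lower bound in \eqref{kato} can fail.

Propositions \ref{parab} and \ref{beta} are proved in Section \ref{opsec}. The upper bound in Theorem \ref{main} is proved in Section \ref{hasec}, the lower bound in Section \ref{lowsec}, and Theorem \ref{counter} in Section \ref{cexsec}.

\section{Consequences}

\begin{ex}[Maximal regularity]
Under (H1--3), the solution of \eqref{heat} with Lipschitz initial value $u\in H^1$ satisfies
\[
\int_0^\infty\|\partial_tU\|^2\,dt=\int_0^\infty\|\dv a(x,\nabla U)\|^2\,dt\approx\|\nabla u\|^2,
\]
with constants depending also on $M$. This applies, for instance, to
\[
a(x,\xi)=A_1(x)\xi+A_2(x)\frac{\xi}{\sqrt{1+|\xi|^2}}
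\]
with any bounded measurable, not necessarily symmetric, matrices for which (H2) holds. By Theorem \ref{counter}, the variational hypothesis in \cite[Theorem 3.6]{HB} cannot be removed for general $H^1$ data, even for smooth perturbations of the heat equation.
\end{ex}

\begin{ex}[Approximation by solutions]
Dorronsoro \cite{Do} showed that $\|\nabla u\|^2$ is comparable to the square sum, over all locations and scales, of the distance from $u$ to the affine functions. By Proposition \ref{beta} and Theorem \ref{main}, for Lipschitz $u$ the affine functions may be replaced by the solutions of any system satisfying (H1--3).
\end{ex}

\section{Operator theory of $\A$}\label{opsec}

In this section only (H1--2) are assumed.

\begin{proof}[Proof of Proposition \ref{parab}]
Put $k(\tau)=\|u-J_{\sqrt\tau}u\|$, so that $2\Q(u)^2=\int_0^\infty k(\tau)^2\tau^{-2}d\tau$. For $w$ in the domain of $\A$, contractivity shows that both $k(\tau)$ and $\|U(\tau)-u\|$ are at most $2\|u-w\|+\tau\|\A w\|$. The choice $w=U(\tau)$ and Hardy's inequality give $\Q(u)^2\lesssim\int\|\partial_tU\|^2$. The choice $w=J_{\sqrt\tau}u$ gives $\|U(\tau)-u\|\le3k(\tau)$.

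For the converse, fix $\delta>0$ and let $y(t)=(U(t+\delta)-U(t))/\delta$. Then $\partial_ty=\dv G$, where $G\cdot\nabla y\ge\kappa|\nabla y|^2$ and $|G|\lesssim|\nabla y|$. Hence $\|y(t)\|$ is nonincreasing and $\int_t^\infty\|\nabla y\|^2\lesssim\|y(t)\|^2$. Testing the identity $y(r+s)-y(r)=\int_r^{r+s}\dv G$ against its left-hand side gives
\[
\int_t^\infty\|y(r+s)-y(r)\|^2\,dr\lesssim s\|y(t)\|^2 .
\]
Moreover $\int_0^hy(r+s)\,ds=\delta^{-1}\int_0^\delta(U(r+s+h)-U(r+s))\,ds$ has norm at most $3k(h)$. Take $h=\eps t$ and compare $y(r)$ with its mean over $(r,r+h)$. This gives
\[
\|y(2t)\|^2\le\frac1t\int_t^{2t}\|y\|^2\le18\,\frac{k(\eps t)^2}{(\eps t)^2}+C\eps\|y(t)\|^2 .
\]
Integrate over a bounded interval $(0,T)$ and absorb the last term by fixing $\eps$ small. We obtain $\int_0^\infty\|y\|^2\lesssim\Q(u)^2$ uniformly in $\delta$.
\end{proof}

Let $\mathcal B(u)^2$ denote the double integral in Proposition \ref{beta}. If $B'\subset B$ have comparable sizes, then $\beta(u,B')\lesssim\beta(u,B)$. So for every dyadic grid and each fixed $\lambda\ge1$,
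\begin{equation}\label{betasum}
\sum_R\beta(u,\lambda R)^2|R|\lesssim\mathcal B(u)^2 .
\end{equation}

Next we glue local solutions. Fix a small constant $\theta=\theta(n)>0$. Let $\rho$ be a $\theta$-Lipschitz function on $\R^n$, bounded above and below by positive constants. Call a dyadic cube $R$ \emph{high} if $\ell(R)>\rho(x)$ for some $x\in R$, and \emph{low} otherwise. In any grid, the maximal low cubes $B$ partition $\R^n$ and satisfy $\ell(B)\le\rho\le3\ell(B)$ on $B$. Their doubles have bounded overlap. Let $v_B$ be a solution in $30B$ attaining $\beta(u,30B)$. By Caccioppoli's inequality,
\begin{equation}\label{vB}
\|\nabla v_B\|_{2B}\lesssim[u]_{30B}.
\end{equation}

\begin{lem}\label{glue}
For $u\in H^1$ there exists $w\in H^1$ such that every maximal low cube $B$ of every grid satisfies
\[
\|\nabla(w-v_B)\|_{2B}+\ell(B)^{-1}\|w-u\|_{2B}\lesssim\beta(u,30B).
\]
\end{lem}

\begin{proof}
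Let $W$ range over the maximal low cubes of one grid. Take a partition of unity $\varphi_W$ with supports in $2W$ and $|\nabla\varphi_W|\lesssim1/\ell(W)$. Let $\tilde v_W$ attain $\beta(u,4W)$, and put $w=\sum\varphi_W\tilde v_W$.

If $2W$ meets $2B$, then $\frac14\le\ell(W)/\ell(B)\le4$ and $4W\subset30B$. Therefore
\[
\|\tilde v_W-v_B\|_{4W}\le2\|u-v_B\|_{4W}\lesssim\ell(B)\beta(u,30B).
\]
Write $w-v_B=\sum\varphi_W(\tilde v_W-v_B)$ on $2B$ and apply Caccioppoli's inequality. This proves the estimate. Finally $w\in H^1$, by \eqref{vB} and $\beta(u,30B)\le[u]_{30B}\lesssim\|\nabla u\|_{30B}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{beta}]
Suppose $\dv a(\nabla w)=f$ in a cube $B$, and let $v\in w+H^1_0(B)$ be a solution. By (H2) and Poincar\'e's inequality,
\begin{equation}\label{replace}
\|w-v\|_B\lesssim\ell(B)^2\|f\|_B .
\end{equation}
With $w=J_tu$ this gives $\beta(u,B(x,t))\lesssim t^{-1}\|u-J_tu\|_{B(x,t)}$. Hence $\mathcal B(u)\lesssim\Q(u)$.

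Conversely, apply Lemma \ref{glue} with $\rho=t$, and put $b_t^2=\sum_W\beta(u,30W)^2|W|$. Then $\|u-w\|\lesssim tb_t$. For $\psi\in H^1$,
\[
|(a(\nabla w),\nabla\psi)|=\Big|\sum_W\big(a(\nabla w)-a(\nabla v_W),\nabla(\varphi_W\psi)\big)\Big|\lesssim b_t\big(\|\nabla\psi\|+t^{-1}\|\psi\|\big).
\]
For $\psi=J_tu-w$, (H2) gives
\[
\|\psi\|^2+\kappa t^2\|\nabla\psi\|^2\le(u-w,\psi)-t^2(a(\nabla w),\nabla\psi).
\]
So $\|\psi\|\lesssim tb_t$, and thus $\|u-J_tu\|\lesssim tb_t$. Integrate in $t$ and use \eqref{betasum}.
\end{proof}

\section{Harmonic analysis of $\A$}\label{hasec}

From now until Section \ref{cexsec}, let $a\in\cl(H)$ and $A=Da(\cdot,0)$. A matrix function is called \emph{elliptic} if the linear field it defines satisfies (H2).

We use Meyers' estimates \cite{Me,Gi}. For all $p>2$ close enough to $2$ and all elliptic $A'$, a function with $\dv A'\nabla w=f$ in $2B$ satisfies
\begin{equation}\label{meyers}
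\|\nabla w\|_{p,B}\lesssim\|\nabla w\|_{2B}+\ell(B)\|f\|_{2B}.
\end{equation}
Also, the $A'$-solution in $B$ with boundary values $\xi x$ satisfies $\|\nabla w\|_{p,B}\lesssim|\xi|$.

Since $Da$ is bounded, we may decrease $\alpha$ in (H3), and this changes $H^{1/\alpha}$ only by a constant factor. So we assume that Meyers' estimates hold for $p=2/(1-\alpha)$ and that $n\alpha\le2$. Put $s=2/\alpha$. Then $1/p+1/s=1/2$ and $2(1+\alpha)\le p$.

If $f$ is an $A$-solution and $v$ an $a$-solution in $B$, with $v-f\in H^1_0(B)$, then (H2--3) give
\begin{equation}\label{close}
\|\nabla(v-f)\|_B\lesssim H\min\big(\|\nabla f\|_{p,B},\|\nabla v\|_{p,B}\big)^{1+\alpha},
\end{equation}
because $|a(\xi)-A\xi|\le H|\xi|^{1+\alpha}$.

Two operations on fields will be used. The \emph{rescaled} field $a_h(\xi)=a(h\xi)/h$ lies in $\cl(Hh^\alpha)$. The field \emph{shifted} by a solution $v$, namely $b(\xi)=a(\nabla v+\xi)-a(\nabla v)$, lies in $\cl(H)$.

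\subsection{Local resolvents}

We replace $J_t$ by an operator which is exactly local and vanishes on solutions. On a cube $R$ put $d(x)=\dist(x,\partial R)/\ell(R)$. Fix a large constant $\mu=\mu(\kappa)$. For $u\in H^1(R)$, Hardy's inequality and the Minty--Browder theorem give a unique $v\in u+H^1_0(R)$ with
\begin{equation}\label{locres}
-\dv a(\nabla v)+\mu(\ell(R)d)^{-2}(v-u)=0 .
\end{equation}
Define
\[
\Theta_R^au=\ell(R)^{-1}d^2(u-v),\qquad Z^a_R=\Theta^a_R-\Theta^A_R .
\]
The operator $\Theta_R^a$ is unchanged by adding a constant to $u$, and it vanishes on solutions. If $b$ is the field shifted by a solution $v_0\in H^1(R)$, then $\Theta^a_Ru=\Theta_R^b(u-v_0)$.

\begin{lem}\label{local}
For $u,u'\in H^1(R)$ and elliptic $A',A''$, we have
\begin{enumerate}
\item[\rm(i)] $\|\Theta^a_Ru-\Theta^a_Ru'\|_R\lesssim[u-u']_R$;
\item[\rm(ii)] $\|\Theta_R^{A'}u-\Theta_R^{A''}u\|_R\lesssim\|A'-A''\|_{s,R}[u]_R$;
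\item[\rm(iii)] $\|Z^a_Ru-Z^a_Ru'\|_R\lesssim H([u]_R+[u']_R)^\alpha[u-u']_R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the unit cube, and write $\|\cdot\|_q$ for the $L_q(R)$ norm. Suppose that $w-z\in H^1_0(R)$ and
\[
-\dv A'\nabla w+\mu d^{-2}(w-z)=\dv G .
\]
Test with $d^{2\sigma}w$, where $\sigma=1$ or $3$. For $\mu$ large the terms containing $\nabla d$ are absorbed, and
\begin{equation}\label{weighted}
\|d^\sigma\nabla w\|_2+\|d^{\sigma-1}w\|_2\lesssim\|d^{\sigma-1}z\|_2+\|d^\sigma G\|_2 .
\end{equation}
Let $G=0$. On a Whitney cube $W$ of $R$, \eqref{meyers} gives
\[
\|d^2\nabla w\|_{L_p(W)}\lesssim\ell(W)^{1-n\alpha/2}\big(\|d\nabla w\|_{L_2(2W)}+\|w-z\|_{L_2(2W)}\big).
\]
Summing over $W$ and using \eqref{weighted} with $\sigma=1$, we get $\|d^2\nabla w\|_p\lesssim\|z\|_2$.

Let $w''$ solve the same problem with $A''$ in place of $A'$. Then $w''-w$ solves the problem for $A''$ with $z=0$ and $G=(A''-A')\nabla w$. By \eqref{weighted} with $\sigma=3$, H\"older's inequality, and invariance under adding constants to $z$,
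\begin{equation}\label{coef}
\|\Theta_R^{A'}z-\Theta_R^{A''}z\|_2\lesssim\|d\,(A'-A'')\|_s[z]_R .
\end{equation}
This implies (ii).

Let $v,v'$ correspond to $u,u'$ in \eqref{locres}. The matrix $\bar A=\int_0^1Da(\nabla v'+r\nabla(v-v'))\,dr$ is elliptic, and $\Theta^a_Ru-\Theta^a_Ru'=\Theta_R^{\bar A}(u-u')$. So \eqref{weighted} gives (i). Taking $u'$ constant, it also gives $\|d\nabla v\|_2\lesssim[u]_R$. Since $|\bar A-A|\le H(|\nabla v|+|\nabla v'|)^\alpha$, it follows that $\|d(\bar A-A)\|_s\lesssim H([u]_R+[u']_R)^\alpha$. Now (iii) follows from \eqref{coef}.
\end{proof}

By (i), $\|\Theta^a_Ru\|_R\lesssim\beta(u,2R)$. Conversely, if $3B\subset R$ and $\ell(B)\approx\ell(R)$, then \eqref{replace} applied to \eqref{locres} gives $\beta(u,B)\lesssim\|\Theta_R^au\|_R$. There are $3^n$ dyadic grids such that every cube $B$ admits such an $R$ in one of them. With \eqref{betasum} and Proposition \ref{beta}, this shows that
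\begin{equation}\label{grids}
\Q(u)^2\approx\sum_{\text{grids}}\ \sum_R\|\Theta^a_Ru\|_R^2|R| .
\end{equation}
For the rest of this section we fix a grid, and $P,Q,R$ denote its cubes.

\subsection{Principal part approximation}

The \emph{principal part} of $\Theta_R^a$ is its value $\gamma_R^a(\xi)$ on the linear function $x\mapsto\xi x$. Put
\[
\nu_R^a(\xi)=\gamma^a_R(\xi)-\gamma_R^A(\xi),\qquad D_R(u)=[u-(\nabla u)_Rx]_R .
\]
By Lemma \ref{local}(i),
\begin{equation}\label{ppa}
\|\Theta^a_Ru-\gamma^a_R((\nabla u)_R)\|_R\lesssim D_R(u).
\end{equation}
The error is controlled by a dyadic form of Dorronsoro's estimate.

\begin{lem}\label{dor}
For $u\in H^1(Q)$, we have $\sum_{R\subset Q}D_R(u)^2|R|\lesssim\int_Q|\nabla u|^2$.
\end{lem}

\begin{proof}
Let $\Delta_j$, $j\ge0$, be the martingale differences on $R$. A function $g\in L_2(R)$ of mean zero can be written as $g=\dv G$ with $G\in H^1_0(R)$ and $\|\nabla G\|_R\lesssim\|g\|_R$. Then
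\[
\int_R(u-(\nabla u)_Rx)\cdot g=-\sum_j\int_R\Delta_j\nabla u\cdot\Delta_jG,\qquad \|\Delta_jG\|_R\lesssim2^{-j}\ell(R)\|g\|_R .
\]
Thus $D_R(u)^2\lesssim\sum_j2^{-j}\|\Delta_j\nabla u\|_R^2$. Multiply by $|R|$, sum over $R$, and use orthogonality.
\end{proof}

\subsection{Carleson measure estimates for linear fields}

The next lemma is the stopping time argument of \cite[Section 5.3]{AKM}, which originates in \cite{AHLMT,AHMT}.

\begin{lem}\label{tb}
Let $\Gamma_R:\R^m\to L_2(R)$, $R\subset Q$, be linear maps. Suppose that for each $P\subset Q$ and each unit vector $e$ there is a function $g$ with
\[
g_P=e,\qquad\|g\|_P\le C_0,\qquad\sum_{R\subset P}\|\Gamma_Rg_R\|_R^2|R|\le\delta^2|P| .
\]
Then $\sum_{R\subset Q}\|\Gamma_R\|^2|R|\le C\delta^2|Q|$, where $C$ depends only on $C_0$ and $m$.
\end{lem}

\begin{proof}
Choose unit singular vectors $e_R$ with $\|\Gamma_R\xi\|_R\ge\|\Gamma_R\|\,|e_R\cdot\xi|$. Put $C_1=3C_0^2$. By a finite covering of the sphere, it suffices to sum over those $R$ with $|e_R-e|\le1/(4C_1)$, for a fixed $e$.

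In $P$, stop at the maximal cubes with $e\cdot g_R<\frac12$ or $|g_R|>C_1$. Since $e\cdot g_P=1$, the Cauchy--Schwarz inequality shows that the cubes of the first kind leave uncovered a set of measure at least $|P|/(4C_0^2)$. Those of the second kind cover at most $|P|/(9C_0^2)$. A relevant cube not contained in a stopping cube has $e_R\cdot g_R\ge\frac14$, so such cubes contribute at most $16\delta^2|P|$. Start with $P=Q$, repeat in each stopping cube, and sum the geometric series.
\end{proof}

A \emph{tree} is a finite set $\T$ of dyadic cubes with a largest element, its \emph{top}, such that the parent and the siblings of every other element belong to $\T$.

\begin{prop}\label{linear}
Let $A',A''$ be elliptic.
\begin{enumerate}
\item[\rm(i)] We have $\sum_{R\subset Q}\|\gamma_R^{A'}\|^2|R|\lesssim|Q|$. For $u\in H^1(Q)$,
\[
\sum_{R\subset Q}\|\Theta^{A'}_Ru\|_R^2|R|\lesssim\int_Q|\nabla u|^2 .
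\]
\item[\rm(ii)] If $\T$ is a tree with top $Q$ and $\|A'-A''\|_{s,R}\le\delta$ for all $R\in\T$, then
\[
\sum_{R\in\T}\|\gamma_R^{A'}-\gamma_R^{A''}\|^2|R|\lesssim\delta^2|Q| .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use Lemma \ref{tb} with $g=\nabla f$, where $f$ is the $A'$-solution in $P$ with boundary values $ex$. Since $\Theta_R^{A'}f=0$ for $R\subset P$, \eqref{ppa} and Lemma \ref{dor} give the first claim of (i). The second then follows from \eqref{ppa}, Lemma \ref{dor} and the dyadic Carleson embedding theorem.

For (ii), let $\Gamma_R=\gamma_R^{A''}-\gamma_R^{A'}$ on $\T$, and $\Gamma_R=0$ elsewhere. Only $P\in\T$ needs to be checked. Let $f''$ be the $A''$-solution in $P$ with boundary values $ex$. Then $\|\nabla(f-f'')\|_P\lesssim\|(A'-A'')\nabla f\|_P\lesssim\delta$ by Meyers' estimate. For $R\in\T$ with $R\subset P$,
\[
\Gamma_Rg_R=\Theta_R^{A''}(f-f'')-(\Theta_R^{A''}-\Theta_R^{A'})(f-g_Rx).
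\]
Estimate the first term by (i), and the second by Lemma \ref{local}(ii) and Lemma \ref{dor}.
\end{proof}

\subsection{Following a martingale by solutions}\label{corsec}

A \emph{martingale} on a tree with top $Q$ is the family of means $\xi_R$ of a function $\xi:Q\to\R^m$ which is constant on the minimal cubes of the tree. The exponent $2$ in the next lemma is essential.

\begin{lem}\label{corona}
There is $c_0>0$ with the following property. Let $\Lambda\ge1$ and $H\le c_0/\Lambda$. Let $\xi$ be a martingale on a tree $\T_0$ with top $Q_0$, with $|\xi|\le1$. Then $\T_0$ can be partitioned into trees $\T$ whose tops $Q$ satisfy
\[
\sum|Q|\lesssim\Lambda^2|Q_0| .
\]
For each of them there are an $a$-solution $v\in H^1(Q)$ and an $A$-solution $f\in H^1(Q)$ such that
\[
\|\nabla(v-f)\|_Q\lesssim H,\qquad\|\nabla v\|_R\lesssim1,\qquad|\xi_R-(\nabla v)_R|\le\Lambda^{-1}\qquad(R\in\T).
\]
The implicit constants are independent of $\Lambda$.
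\end{lem}

\begin{proof}
(i) Let $\Pi_P$ be the orthogonal projection of $L_2(P;\R^m)$ onto the gradients of $A$-solutions in $H^1(P)$. Define a symmetric matrix by $U_P\eta=(\Pi_P\eta)_P$, for constant $\eta$. Then $\eta\cdot U_P\eta=\|\Pi_P\eta\|_P^2$. If $f$ is the $A$-solution with boundary values $\eta x$, then
\[
|\eta|^2=(\Pi_P\eta\cdot\nabla f)_P\lesssim\|\Pi_P\eta\|_P|\eta| .
\]
Hence $cI\le U_P\le I$.

Let $\cP$ be a finite partition of $P$ into dyadic cubes, and put $V=\sum_{R\in\cP}|R|U_R-|P|U_P$. The restriction of a solution is a solution, so by Pythagoras' theorem
\[
\sum_{R\in\cP}\int_R|\Pi_R\eta-\Pi_P\eta|^2=\eta\cdot V\eta .
\]
In particular $V\ge0$. Put $\Psi_R=|\xi_R|^2+\tr U_R+\tr U_R^2$, which is bounded, and $\delta(P,\cP)=\sum_{R\in\cP}|R|\Psi_R-|P|\Psi_P$. Then
\[
\delta(P,\cP)=\sum_{R\in\cP}|R|\big(|\xi_R-\xi_P|^2+\tr(U_R-U_P)^2\big)+\tr V+2\tr(U_PV),
\]
and every term on the right is nonnegative. Take $\eta=U_P^{-1}\xi_P$, and define $f$ by $\nabla f=\Pi_P\eta$. Then $\|\nabla f\|_P\lesssim1$ and
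\[
\xi_R-(\nabla f)_R=(\xi_R-\xi_P)+(U_P-U_R)\eta+(\Pi_R\eta-\Pi_P\eta)_R .
\]
Consequently, for every such partition,
\begin{equation}\label{variance}
\sum_{R\in\cP}|R|\,|\xi_R-(\nabla f)_R|^2\lesssim\delta(P,\cP).
\end{equation}

(ii) We construct the trees from a sequence of \emph{roots}, the first being $Q_0$. Fix $j=j(n)$ so that the cubes of generation $j$ in $P$ which touch $\partial P$ cover at most $|P|/8$. Let $P\in\T_0$ be a root, with $f$ as in (i).

Each cube $R\in\T_0$ in $P$ of generation less than $j$ forms a tree by itself. For such a tree we use the $a$-solution and the $A$-solution in $R$ with boundary values $\xi_Rx$. By \eqref{close} they have the required properties.

The cubes of generation $j$ which touch $\partial P$ become new roots. On each of the other cubes $Q$ of generation $j$, we have $\|\nabla f\|_{p,Q}\lesssim1$ by \eqref{meyers}. Let $v$ be the $a$-solution in $Q$ with $v-f\in H^1_0(Q)$. Then $\|\nabla(v-f)\|_Q\lesssim H$ by \eqref{close}. Call $R\subset Q$ \emph{bad} if one of the following holds:
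\[
|\xi_R-(\nabla f)_R|>\tfrac1{2\Lambda},\qquad|(\nabla f-\nabla v)_R|>\tfrac1{2\Lambda},\qquad\|\nabla v\|_R>C_2 .
\]
If $Q$ is bad or not in $\T_0$, it becomes a new root. Otherwise we grow a tree with top $Q$. The children of a cube in the tree are added if they lie in $\T_0$ and none of them is bad. If not, they all become new roots. These trees have the required properties.

The new roots form a finite partition $\cP$ of $P$. Those outside $\T_0$ are \emph{terminal}, and we repeat the construction in the others.

(iii) A non-terminal new root either touches $\partial P$ and has generation $j$, or is bad, or has a bad sibling in $\cP$. By \eqref{variance} and Chebyshev's inequality, the bad cubes in $\cP$ have total measure at most
\[
C\Lambda^2\delta(P,\cP)+C(\Lambda^2H^2+C_2^{-2})|P| .
\]
Choose $C_2$ large and $c_0$ small. Then the non-terminal new roots have total measure at most $\frac12|P|+C\Lambda^2\delta(P,\cP)$.

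Now sum over all non-terminal roots $P$. The sum of the $\delta(P,\cP)$ telescopes and is $O(|Q_0|)$, because the terminal roots partition $Q_0$. Therefore $\sum|P|\lesssim\Lambda^2|Q_0|$. The tops constructed from $P$ have total measure at most $(j+1)|P|$, which completes the proof.
\end{proof}

\subsection{The nonlinear Carleson measure estimate}

We first treat a weak nonlinearity.

\begin{prop}\label{newton}
There is $H_1>0$ such that, if $H\le H_1$ and $\xi$ is a martingale with $|\xi|\le1$ on a tree $\T_0$ with top $Q_0$, then
\[
\sum_{R\in\T_0}\|\nu^a_R(\xi_R)\|_R^2|R|\lesssim H^2|Q_0| .
\]
\end{prop}

\begin{proof}
Fix an integer $T$. Let $E(H)$ be the supremum of the left-hand side divided by $|Q_0|$, over all $a\in\cl(H)$, all trees with at most $T$ generations, and all such martingales. Lemma \ref{local}(iii) gives $E(H)\lesssim TH^2$.

Let $H\le c_0/\Lambda$ and apply Lemma \ref{corona}. Consider one tree $\T$, with top $Q$ and solutions $v,f$. Let $b$ be the field shifted by $v$, and put $A'=Db(\cdot,0)=Da(\nabla v)$. For $R\in\T$,
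\[
\|A'-A\|_{s,R}\le H\|\nabla v\|_R^\alpha\lesssim H .
\]
The martingale $\eta_R=\xi_R-(\nabla v)_R$ is bounded by $1/\Lambda$ on $\T$. With $z=\xi_Rx-v$, we have
\[
\nu_R^a(\xi_R)=\Theta^b_Rz-\Theta_R^A(z+v)=Z_R^bz+(\Theta_R^{A'}-\Theta_R^A)z-\Theta_R^A(v-f).
\]
Here $[z]_R\lesssim1$ and $[z-\eta_Rx]_R=D_R(v)$. So Lemma \ref{local}(ii) and (iii) give
\[
\nu_R^a(\xi_R)=\nu_R^b(\eta_R)+(\gamma_R^{A'}-\gamma_R^A)\eta_R-\Theta_R^A(v-f)+O(HD_R(v)).
\]
By Proposition \ref{linear} and Lemma \ref{dor}, the last three terms contribute $O(H^2|Q|)$ to the square sum over $\T$. For the first term,
\[
\nu_R^b(\eta_R)=\Lambda^{-1}\nu_R^{b_{1/\Lambda}}(\Lambda\eta_R),\qquad b_{1/\Lambda}\in\cl(H\Lambda^{-\alpha}).
\]
It therefore contributes at most $\Lambda^{-2}E(H\Lambda^{-\alpha})|Q|$. Summing over the trees, we obtain
\[
E(H)\le C_3E(H\Lambda^{-\alpha})+C_3\Lambda^2H^2,
\]
with $C_3$ independent of $\Lambda$ and $T$. Fix $\Lambda\ge2$ with $C_3\Lambda^{-2\alpha}\le\frac12$, and put $H_1=c_0/\Lambda$. The finite number $e=\sup_{0<H\le H_1}E(H)/H^2$ satisfies $e\le\frac12e+C_3\Lambda^2$. This bounds $e$ independently of $T$.
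\end{proof}

The smallness of $H$ is removed by increasing the martingale in small steps.

\begin{prop}\label{large}
For any $H$, and any martingale with $|\xi|\le1$ on a tree $\T_0$ with top $Q_0$,
\[
\sum_{R\in\T_0}\|\gamma^a_R(\xi_R)\|_R^2|R|\lesssim\exp(CH^{1/\alpha})|Q_0| .
\]
\end{prop}

\begin{proof}
Choose an integer $k\lesssim1+H^{1/\alpha}$ such that $h=1/k$ satisfies $H(2h)^\alpha\le H_1$. We claim that for $0\le i\le k$, the tree $\T_0$ can be partitioned into trees whose tops have total measure at most $C^i|Q_0|$, each carrying an $a$-solution $v$ on its top with
\[
\|\nabla v\|_R\le Cih,\qquad|ih\,\xi_R-(\nabla v)_R|\le h
\]
for all its cubes $R$. For $i=0$ take $v=0$.

Given such a tree and $v$, let $b$ be the shifted field. Apply Lemma \ref{corona} with $\Lambda=2$ to the field $b_{2h}$ and the martingale $((i+1)h\xi_R-(\nabla v)_R)/(2h)$, which is bounded by $1$. If $\tilde v$ is one of the resulting $b_{2h}$-solutions, then $v+2h\tilde v$ is an $a$-solution with the properties required at step $i+1$. This proves the claim.

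Take $i=k$, and consider one tree with top $Q$. Let $b$ be the shifted field, $A'=Db(\cdot,0)$ and $\eta_R=\xi_R-(\nabla v)_R$. By Lemma \ref{local}(i),
\[
\gamma^a_R(\xi_R)=\Theta^b_R(\xi_Rx-v)=\gamma_R^{A'}\eta_R+h\,\nu_R^{b_h}(\eta_R/h)+O(D_R(v)).
\]
By Propositions \ref{linear} and \ref{newton} and Lemma \ref{dor}, the square sum over the tree is $O(|Q|)$. Now sum over the trees.
\end{proof}

\begin{lem}\label{homog}
Let $F_R:\R^m\to[0,\infty)$ vanish at $0$. Suppose that for all $h\le h_0$,
\[
\sum_{R\in\T}F_R(\xi_R)^2|R|\le K^2h^2|Q|
\]
whenever $\xi$ is a martingale bounded by $h$ on a tree $\T$ with top $Q$. Then $\sum_RF_R(\xi_R)^2|R|\lesssim K^2\|\xi\|^2$ for all $\xi\in L_2(\R^n)$ with $\|\xi\|_\infty\le h_0$.
\end{lem}

\begin{proof}
Let $m_R$ be the supremum of $|\xi_{R'}|$ over all cubes $R'$ whose parent strictly contains $R$. Then $m_R\to0$ as $\ell(R)\to\infty$, and siblings have the same value. For $h=2^{-k}h_0$, the cubes with $h/2<m_R\le h$ inside a maximal such cube form an increasing union of trees. These maximal cubes have total measure at most $2^n|\{\xi^*>h/2\}|$, where $\xi^*$ is the dyadic maximal function. Sum over $k\ge0$ and use Doob's inequality.
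\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $h_0=\|\nabla u\|_\infty$. Proposition \ref{large}, applied to the fields $a_h$, shows that $F_R=\|\gamma^a_R(\cdot)\|_R$ satisfies the hypothesis of Lemma \ref{homog} with $K\lesssim e^{CM}$. Apply that lemma with $\xi=\nabla u$, and then use \eqref{ppa}, Lemma \ref{dor} and \eqref{grids}.
\end{proof}

\section{The reverse estimate}\label{lowsec}

In the linear theory the lower bound follows by duality, which is not available here. We instead apply the linear theorem to a truncation of $u$. Let $\Q_A$ be the functional \eqref{kato} for the linear field $A$. Then
\begin{equation}\label{linkato}
\Q_A(w)\approx\|\nabla w\|\qquad(w\in H^1).
\end{equation}
This is \cite[Theorem 2.7]{AKM} for the operator $\left[\begin{smallmatrix}0&-\dv A\\ \nabla&0\end{smallmatrix}\right]$ and the vector $(0,\nabla w)$.

\begin{prop}\label{trunc}
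There is $H_2>0$ such that, if $H\le H_2$, then for all $u\in H^1$,
\[
\int_{\R^n}\min(|\nabla u|,1)^2\lesssim\Q(u)^2 .
\]
\end{prop}

\begin{proof}
For $\rho_0>0$ define
\[
\rho_*(x)=\sup\big(\{0\}\cup\{\ell(B)-\theta\dist(x,B):\ [u]_B>1\}\big),\qquad\rho=\max(\rho_*,\rho_0),
\]
where $B$ ranges over all cubes. The function $\rho$ is $\theta$-Lipschitz. It is bounded because $[u]_B\lesssim|B|^{-1/2}\|\nabla u\|$. Let $w$ be given by Lemma \ref{glue}. By \eqref{betasum} and Proposition \ref{beta},
\begin{equation}\label{uw}
\int\rho^{-2}|u-w|^2\lesssim\Q(u)^2 .
\end{equation}

(i) We show that $\|\nabla w\|\lesssim\Q(u)$. Fix a grid. A maximal low cube $B$ has $[u]_{30B}\le1$, by the definition of $\rho$. So $\|\nabla v_B\|_{2B}+\|\nabla w\|_B\lesssim1$. Every high cube $R$ is a union of such cubes, and therefore $\|\nabla w\|_R\lesssim1$. By Lemma \ref{local},
\[
\|\Theta^A_Rw\|_R\lesssim\|\Theta^a_Ru\|_R+[u-w]_R+\|\nu_R^a((\nabla w)_R)\|_R+HD_R(w).
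\]
We square and sum over the high cubes. The first two terms contribute $O(\Q(u)^2)$, by \eqref{grids} and \eqref{uw}. The last contributes $O(H^2\|\nabla w\|^2)$, by Lemma \ref{dor}. The same bound holds for the third term if $H_2$ is small. To see this, apply Proposition \ref{newton} to the rescaled fields, and then Lemma \ref{homog} to the bounded function which equals $(\nabla w)_B$ on each $B$.

For the low cubes, let $f_B$ now denote the $A$-solution in $B$ with the boundary values of $v_B$. By \eqref{close}, and by \eqref{meyers} for the linear equation $\dv\bar A\nabla v_B=0$ with $\bar A=\int_0^1Da(r\nabla v_B)\,dr$, we have $\|\nabla(v_B-f_B)\|_B\lesssim H\|\nabla v_B\|_{2B}$. Proposition \ref{linear}(i) and Lemma \ref{glue} then give
\[
\sum_{R\subset B}\|\Theta_R^Aw\|_R^2|R|\lesssim\int_B|\nabla(w-f_B)|^2\lesssim\beta(u,30B)^2|B|+H^2\int_{2B}|\nabla w|^2 .
\]
Sum over $B$ and over the grids. By \eqref{linkato} and \eqref{grids} for the field $A$,
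\[
\|\nabla w\|^2\lesssim\Q(u)^2+H^2\|\nabla w\|^2 .
\]
The last term is absorbed when $H_2$ is small.

(ii) Suppose $\rho_*(x)>\rho_0$. Choose $B$ with $[u]_B>1$ and $\ell(B)-\theta\dist(x,B)>\rho(x)/2$. Then $x\in(3/\theta)B$, and $\rho\lesssim\ell(B)$ on $B$. By Poincar\'e's inequality,
\[
|B|\le[u]_B^2|B|\lesssim\int_B\big(|\nabla w|^2+\rho^{-2}|u-w|^2\big).
\]
The Vitali covering lemma, (i) and \eqref{uw} give $|\{\rho_*>\rho_0\}|\lesssim\Q(u)^2$.

Let $\rho_0\to0$. Then $|\{\rho_*>0\}|\lesssim\Q(u)^2$. A subsequence of the functions $w$ converges weakly in $H^1$. By \eqref{uw}, the limit equals $u$ almost everywhere on $\{\rho_*=0\}$, and so the two gradients also agree there. Hence $\int_{\{\rho_*=0\}}|\nabla u|^2\lesssim\Q(u)^2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
If $H=0$, use \eqref{linkato}. Otherwise apply Proposition \ref{trunc} to $a_h$ and $u/h$, where $h=(H_2/H)^{1/\alpha}$. This gives $\int\min(|\nabla u|,h)^2\lesssim\Q(u)^2$. Finally $|\nabla u|\lesssim(1+M)\min(|\nabla u|,h)$.
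\end{proof}

\section{Counterexamples}\label{cexsec}

We first find a Lipschitz function on $\R^4$ whose values along a random walk are strongly correlated with independent signs. Let $J\ge1$, $T=2^J$ and $r\ge1$ be integers. Consider four independent simple random walks with steps $\pm(rT)^{-1/2}$, each stopped on leaving $(-L,L)$. Here $L$ is an absolute constant chosen below. Let $X_k\in\R^4$ be their position after $kr$ steps, for $0\le k\le T$. Let $\sigma_1,\dots,\sigma_T$ be further independent random signs.

\begin{lem}\label{walk}
For $r$ large, there is a random smooth $1$-Lipschitz function $G:\R^4\to\R$, determined by the walks and the signs, such that $G(0)=0$ and
\[
\sum_{k=1}^T\E\,\sigma_kG(X_k)\gtrsim(JT)^{1/2}.
\]
Its derivatives of each positive order are bounded.
\end{lem}

\begin{proof}
Let $\eta=cJ^{-1/2}$. Let $\cK$ be the set of $k\in\{1,\dots,T\}$ such that
\[
|X_k-X_l|>\eta\,(|k-l|/T)^{1/2}\quad\text{for all }l\in\{0,\dots,T\}\setminus\{k\}.
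\]
Suppose for a moment that $X_k$ is Brownian motion in $\R^4$ at time $k/T$. The probability that Brownian motion enters the ball of radius $\varrho$ about its starting point after time $t$ is $O(\varrho^2/t)$. So each dyadic range of $|k-l|$ violates the condition with probability $O(\eta^2)$, and $k\in\cK$ with probability at least $7/8$ if $c$ is small. For $L$ large, the path stays in $(-L,L)^4$ up to time $1$ with probability at least $7/8$. Both events are open. By Donsker's theorem, our walks satisfy $\mathbf P(k\in\cK)\ge\frac12$ for all $k$ when $r$ is large.

For a dyadic interval $I\subset[0,T]$ with $|I|\ge2$, let $h_I$ be the tent function of height $1$ supported on $I$. Put
\[
Y_I=\sum_{k\in\cK}\sigma_kh_I(k),\qquad F(k)=\sum_I\operatorname{sgn}(Y_I)(|I|/T)^{1/2}h_I(k).
\]
Then $F(0)=0$ and
\[
|F(k)-F(l)|\lesssim\sum_{i}(2^i/T)^{1/2}\min(1,2^{-i}|k-l|)\lesssim(|k-l|/T)^{1/2}.
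\]
So for a small $c'>0$, the assignment $X_k\mapsto c'\eta F(k)$, $k\in\cK\cup\{0\}$, is $1$-Lipschitz. Let $G$ be its McShane extension.

Given the walks, $G$ is independent of $\sigma_k$ for $k\notin\cK$. By Khintchine's inequality and $\sum_kh_I(k)^2\approx|I|$,
\begin{align*}
\sum_k\E\,\sigma_kG(X_k)&=c'\eta\sum_I(|I|/T)^{1/2}\,\E|Y_I|\\
&\gtrsim\eta\,T^{-1/2}\sum_I\E\sum_{k\in\cK}h_I(k)^2\gtrsim\eta JT^{1/2}.
\end{align*}
The probability space is finite. We may therefore mollify $G$ at a small enough scale and subtract its value at $0$.
\end{proof}

Let $c_k$ be the conditional expectation of $\sigma_kG(X_k)$, given the coin tosses for the first $kr$ steps and given $\sigma_1,\dots,\sigma_{k-1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{ck}
\sum_k\E c_k^2\gtrsim J .
\end{equation}

Let $n\ge5$ and $N=1$. Write $x'=(x_1,\dots,x_4)$, and similarly $\xi'$ and $\nabla'$.

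\begin{prop}\label{block}
Let $\eps>0$ be small. For each $J$ there are a field $a(x,\xi)=\xi+\eps b(x,\xi')e_n$ and a function $u$ with the following properties. The function $b$ takes finitely many values in $x$, each as in Lemma \ref{walk}, and vanishes for $x\notin[0,1]^n$. The function $u$ is supported in $[-1,2]^n$ and $\|\nabla u\|_\infty\lesssim1$. Moreover
\[
\sum_{R\subset[0,1]^n}\beta(u,R)^2|R|\gtrsim\eps^2J,
\]
where the sum is over standard dyadic cubes.
\end{prop}

\begin{proof}
We realize the coin tosses as binary digits at widely separated places. Let $g>r$ be a large integer. The $r$ steps of the $i$th walk from $X_{k-1}$ to $X_k$ are decided by the digits of $x_i$ in places $(2k-1)g+1,\dots,(2k-1)g+r$. The sign $\sigma_k$ is $+1$ or $-1$ according as the digit of $x_n$ in place $2kg+1$ is $0$ or $1$.

Put $b(x,\cdot)=G$ for $x\in[0,1]^n$. The $i$th coordinate $X_T^i$ is a bounded periodic function of $x_i$ with mean zero. Define
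\[
u(x)=\chi(x)\sum_{i=1}^4\int_0^{x_i}X_T^i,
\]
where $\chi$ is a smooth cut-off, equal to $1$ on $[0,1]^n$ and supported in $[-1,2]^n$.

Fix $k$ and a dyadic cube $R\subset[0,1]^n$ of side $2^{-2kg}$. On $R$, both $X_k$ and $c_k$ are constant, and $c_k=(\sigma_kb(\cdot,X_k))_R$. We claim that
\begin{equation}\label{lowerbeta}
\beta(u,R)\gtrsim\eps|c_k|-o(1)\qquad(g\to\infty),
\end{equation}
uniformly in $R$. By \eqref{ck}, this proves the proposition.

Rescale $R$ to the unit cube, preserving gradients. By the martingale property, after subtracting a constant, $u=X_k\cdot x'+o(1)$ uniformly. The sign $\sigma_k$ becomes $\sigma(x_n)$, equal to $1$ on $(0,\frac12)$ and $-1$ on $(\frac12,1)$. Also
\[
b(x,X_k)=\Phi(x_n,\,2^gx',\,2^{2g}x_n,\,2^{3g}x',\dots).
\]
Here $\Phi$ belongs to a finite set of periodic step functions independent of $g$. Its mean over all variables but the first is $c_k\sigma(x_n)$ plus a constant.

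Let $q$ be the periodic solution of mean zero of $\Delta q=\partial_n(b(x,X_k))$. Let $q_1(x_n)$ be the periodic primitive of $\sigma$ of mean zero. Then
\begin{equation}\label{corr}
\|q-c_kq_1\|_R+\|\nabla'q\|_R=o(1).
\end{equation}
Indeed, $\Phi$ is a finite sum of products of step functions of one variable. Replacing these by Fej\'er means changes $b(x,X_k)$ by an amount which is small in $L_2$, uniformly in $g$. So it suffices to consider single exponentials. Those involving only the first variable produce $c_kq_1$. Any other has a frequency $\omega$ with $|\omega|\to\infty$, and either $|\omega'|/|\omega|\to0$ or $|\omega_n|/|\omega|\to0$. Hence the multipliers $\omega_n/|\omega|^2$ and $\omega'\omega_n/|\omega|^2$ tend to zero, which proves \eqref{corr}.

Put $v=X_k\cdot x'-\eps q$, so that $\Delta v=-\eps\partial_n(b(x,X_k))$. Let $w$ be any solution in $R$, and put $z=w-v$. Then
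\[
\Delta z=-\eps\,\partial_n\big(b(x,\nabla'w)-b(x,X_k)\big),\qquad|b(x,\nabla'w)-b(x,X_k)|\le|\nabla z|+\eps|\nabla'q| .
\]
Caccioppoli's inequality gives $\|\nabla z\|_{R/2}\lesssim\|z\|_R+o(1)$. Since $q_1$ has a corner at $x_n=\frac12$, we can fix $\psi\in C_c^\infty(R/2)$ with $\int q_1\Delta\psi=1$. The equation for $z$ yields
\[
\Big|\int z\,\Delta\psi\Big|\lesssim\eps\|z\|_R+o(1).
\]
By \eqref{corr}, $z=(w-u)+\eps c_kq_1+o(1)$ in $L_2(R)$. Therefore
\[
\eps|c_k|\lesssim\|w-u\|_R+\eps^2|c_k|+o(1).
\]
For small $\eps$ this gives \eqref{lowerbeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
We may assume that $\eps$ is small. Let $a^i,u^i$ be given by Proposition \ref{block} with $J=4^i$. Choose numbers $M_i\ge1$, and powers of two $s_i$ with $M_i^2s_i^n\approx2^{-i}$. Since $\sum s_i<\infty$, there are points $x^i\in s_i\mathbf Z^n$ such that the cubes $x^i+s_i[-1,2]^n$ are disjoint and lie in a bounded set. On the $i$th cube put
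\[
a(x,\xi)=M_i\,a^i\Big(\frac{x-x^i}{s_i},\frac\xi{M_i}\Big),\qquad u(x)=M_is_i\,u^i\Big(\frac{x-x^i}{s_i}\Big).
\]
Elsewhere put $a(x,\xi)=\xi$ and $u=0$. Then $a(x,\xi)-\xi$ is $\eps$-Lipschitz in $\xi$, and $\|\nabla u\|^2\lesssim\sum2^{-i}<\infty$. By Proposition \ref{beta} and \eqref{betasum},
\[
\Q(u)^2\gtrsim\eps^2\sum_i4^i2^{-i}=\infty .
\]
For (i), take $M_i=1$. For (ii), take $M_i$ so large that, on the $i$th cube, the derivatives of $a$ in $\xi$ of orders $2,\dots,i$ are bounded by $1$.
\end{proof}

\end{document}
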